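# Deterministic Routing and Sorting on the Hypercube in Logarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In permutation routing, every node of a network holds a packet, and the packets must reach distinct destinations that are not known in advance. Valiant and Brebner showed in 1981 that on the $N$-node hypercube, $O(\log N)$ steps suffice if packets are first sent to random nodes. Whether randomness is necessary has remained open. The fastest known deterministic algorithm, due to Cypher and Plaxton, takes $O(\log N(\log\log N)^2)$ steps, or $O(\log N\log\log N)$ steps after off-line preprocessing.

We give a uniform deterministic algorithm that routes every permutation in $O(\log N)$ communication steps, which is optimal. It uses one port per step and stores $O(1)$ words per node. The starting point is the Fourier analysis of Valiant load balancing with leakage, introduced by Baral et al. for reconfigurable networks. We first use spraying along a fixed list of shifts to route any traffic that follows a small family of affine maps. We then show that a deterministic hashing pass puts arbitrary traffic into this form. Finally, we sort $N$ keys of $O(\log N)$ bits in $O(\log N)$ steps. Both algorithms also run on the shuffle-exchange network.

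## 1 Introduction

Moving data between processors is the basic operation of a parallel computer, and the hypercube is the classical setting in which to study it. Its $N=2^n$ nodes are the $n$-bit strings, with two nodes adjacent when they differ in one bit. A permutation known in advance can be routed in $2n-1$ steps [Ben65]. In the *on-line* problem, each node knows only the destination of its own packet.

Randomization solves the on-line problem in $O(\log N)$ steps [VB81]. The deterministic situation is less satisfactory. If each path depends only on its endpoints, then $\Omega(\sqrt N/\log N)$ steps are required [BH85, KKT91]. Adaptive algorithms do much better by sorting the packets. Bitonic sort takes $O(\log^2N)$ steps [Bat68]. Sharesort takes $O(\log N(\log\log N)^2)$ steps, and its non-uniform version takes $O(\log N\log\log N)$ [CP93]. To our knowledge these bounds, which date from 1990, are still the best known for deterministic routing and for sorting one-word keys.

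It is a long-standing question whether deterministic routing on the hypercube can match the diameter bound $\Omega(\log N)$; see [Lei92, Chapter 3] for background. We show that it can.

- **Routing.** Every partial permutation is routed on-line in $O(\log N)$ steps, with constant-size queues and no precomputed tables.
- **Sorting.** The same bound holds for sorting $N$ keys of $O(\log N)$ bits.
- **Bounded degree.** Both results carry over to the shuffle-exchange and de Bruijn networks.

### 1.1 Summary of results and techniques

Baral, Kleinberg, Martin, Rogers, Wilson and Zhang [BKM+26] design schedules for reconfigurable networks using *Valiant load balancing (VLB) with leakage*. Traffic is sprayed forward from its source and backward from its destination, along a fixed list of shifts in an abelian group. A bound on Fourier coefficients shows that both sprays are nearly uniform. The two sprays can then be joined, apart from a small unmatched portion.

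We apply this idea in the group $\mathbb F_2^m$, where a shift is a translation of the hypercube. In [BKM+26], leakage reduces throughput. Here we make it polynomially small, and $N^{1-c}$ leaked packets can be delivered separately in $O(\log N)$ steps [NS82]. Spraying lets us handle traffic of the following kind.

**Definition 1.** A set of packets is *affinely labeled* if each packet carries a short string $\sigma$, and its position is related to its destination by an $\mathbb F_2$-affine map that depends only on $\sigma$.

The second ingredient is a *hashing pass*, which rearranges an arbitrary input so that almost all packets are affinely labeled, with labels of only $\varepsilon n$ bits. Together they give our main theorem.

**Theorem 1.** *In the model of Section 2, there are uniform deterministic algorithms with the following guarantees.*

1. **(Routing)** *Any partial permutation on the $N$-node hypercube is routed in $O(\log N)$ steps.*
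2. **(Sorting)** *Any $N$ keys of $O(\log N)$ bits, one per node, are sorted in $O(\log N)$ steps.*
3. **(Bounded degree)** *Both bounds hold on the $N$-node shuffle-exchange and de Bruijn networks.*

Two points about the scope of the theorem should be made. First, we count communication steps, and allow $\operatorname{poly}(\log N)$ local bit operations in each. Sharesort needs only $O(1)$ word operations per step. Second, our algorithms inspect the bits of the keys, so they do not settle the complexity of comparison sorting on the hypercube. The hidden constants are large.

Section 3 routes affinely labeled traffic. A single affine permutation is easy to route, but the packets with a given label may be spread very unevenly. After spraying, each label has nearly constant density, and can be given its own share of the network.

Section 4 describes the hashing pass. It fixes $\Theta(\log n)$ address bits at a time, by choosing a linear hash function that balances the keys in a small subcube. The difficulty is that a hash function takes more bits to describe than it produces. We overcome this by reusing each function at many levels of a tree built on the sorted keys.

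Section 5 combines the two ingredients in a recursion whose dimensions sum to at most $0.9n$, proving Theorem 1.1. Section 6 proves Theorems 1.2 and 1.3.

### 1.2 Related work

**Randomized routing and sorting.** Logarithmic-time randomized algorithms are known for routing [VB81], for routing with constant queues on the butterfly [Ran91], and for sorting [RV87]. Vöcking [Vöc01] obtains $n+o(n)$ routing steps on the hypercube, either with randomization or off-line.

**Deterministic algorithms.** The closest earlier result is Sharesort [CP93]. Like it, we rely on the sparse sorting algorithm of Nassimi and Sahni [NS82]. Deterministic logarithmic time was previously known on networks wired with expanders [AKS83, Lei85, Upf92]. Comparator networks with hypercubic wiring need superlogarithmic depth [PS94].

**Borrowed techniques.** Forward and backward spraying with leakage, and its analysis by Parseval's identity, come from [BKM+26], which does not consider on-line permutation routing. Our shifts form a small-bias set [NN93, AGHP92]. The hashing pass uses universal hashing [CW79], word packing [AH97] and multiplicative weights [LW94]. Its reuse of one seed on several prefixes is inspired by block-source extraction [NZ96, Ta96]. We also use combining [Ran91] and binary search on prefix length [Wil83].

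## 2 Definitions

Throughout, $n=\log_2N$ is sufficiently large, and a *word* is a string of $O(n)$ bits. Keys and packets are words.

**Definition 2.** In one *step*, every node exchanges a word with its neighbor across one dimension and performs $\operatorname{poly}(n)$ bit operations. Between steps, a node retains $O(1)$ words. An algorithm is *normal* if all nodes use the same dimension in each step, and the dimensions of consecutive steps differ by at most one.

**Definition 3.** A *$d$-subcube* is obtained by fixing all address bits outside an interval of $d$ dimensions. We call $d$ *large* if $d\ge C\log n$, for a sufficiently large constant $C$ that may depend on the other constants in the statement. A set of items in a $d$-subcube is *sparse* if it has size $O(2^{(1-c)d})$ for a constant $c>0$.

**Definition 4.** A *partial permutation* consists of at most one packet per node, with distinct destinations. We write $R(d)$ for the number of steps our algorithm takes to route one inside a $d$-subcube.

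Subroutines run simultaneously in all parallel subcubes, padded to their worst-case running times. The following facts are standard, and the algorithms in Facts 1 and 2 are normal [Lei92, Chapter 3].

**Fact 1.** In a $d$-subcube, each of these operations takes $O(d)$ steps:

- broadcast, and segmented prefix computation for an associative operation on words;
- transposition, in which every node cuts a word into $2^d$ equal pieces and sends one to each node;
- routing an order-preserving partial permutation, and hence a cyclic shift.

**Fact 2** ([NS82]). A sparse set of items can be sorted into the first nodes of a $d$-subcube in $O(d)$ steps. With Fact 1, it can therefore be delivered to any distinct addresses in $O(d)$ steps.

**Fact 3** (Columnsort [Lei85]). An array with $a$ rows and $b$ columns, where $b\mid a$ and $a\ge2b^2$, can be sorted by four rounds of sorting columns. The rounds are separated by transposing permutations and cyclic shifts.

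**Lemma 1.** *Let $F$ be an invertible affine map of $\mathbb F_2^d$, known to all packets in a $d$-subcube. In $O(d)$ steps, the packet at each node $x$ can be moved to $F(x)$.*

*Proof.* A unit triangular matrix can be applied in place, one coordinate at a time, in a single sweep of the dimensions. Each update either swaps or fixes the two ends of an edge, so no packets collide. A translation takes one more sweep.

It remains to factor an invertible matrix into three unit triangular ones. For $i=1,\dots,d$, if the $i$th leading principal minor vanishes, add a later row to row $i$ to make it nonzero. A suitable row exists because the first $i$ columns have rank $i$. These operations amount to multiplication by an upper triangular matrix, and the result has an LU factorization. ∎

All algorithms below are composed of such sweeps. Idle steps connect the dimensions used by consecutive subroutines, at a cost proportional to the dimension of the calling routine. So all of them are normal.

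## 3 Routing Affinely Labeled Traffic by Fourier Analysis

Fix $k\le d$, and write an address in a $d$-subcube as $(u,\ell)$, where $u\in\mathbb F_2^{d-k}$ and $\ell$ consists of the low $k$ bits. The nodes with a given $u$ form a *block*, and those with a given $\ell$ form a *layer*. The goal of this section is the following theorem.

**Theorem 2.** *Let $k=20\kappa\le d$ be large. Suppose each node of a $d$-subcube holds at most one packet, and each packet has a label $\sigma\in\{0,1\}^\kappa$. Each of the following tasks can be performed while setting aside only $O(2^{d-\kappa})$ packets.*

1. **(Separating labels)** *If no label occurs more than $2^{d-\kappa}$ times, move every packet to a layer whose index begins with its label. This takes $O(d)+2R(k)$ steps.*
2. **(Affine moves)** *Suppose each label specifies an invertible affine map $F_\sigma$ of $\mathbb F_2^{d-k}$, and a packet with label $\sigma$ in block $u$ has target block $F_\sigma(u)$. If no block is the target of more than $2^k$ packets, move every packet to its target block. This takes $O(d)+4R(k)$ steps.*

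*Afterwards each node again holds at most one of the remaining packets.*

We say that the packets set aside *leak*. We use one tool from the next section, which does not depend on this one. By Lemma 6, applied to the list of all $k/2$-bit strings, packets in a block can be counted and ranked by a $k/2$-bit attribute in $O(k)$ steps.

### 3.1 Hops with Leakage

**Definition 5.** In a *hop*, each packet has a *type* $\theta$ of at most $k/2$ bits. Each type has an integer *capacity* $c_\theta$, with $\sum_\theta c_\theta\le2^k$, and an invertible affine map $G_\theta$ of $\mathbb F_2^{d-k}$. We reserve $c_\theta$ consecutive layers for type $\theta$, in order of $\theta$. From every block $u$, up to $c_\theta$ packets of type $\theta$ move to the reserved layers of block $G_\theta(u)$. Any excess leaks.

**Lemma 2.** *If node $\theta$ of every block knows $c_\theta$, and every packet knows its map, then a hop takes $O(d)+R(k)$ steps.*

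*Proof.* Prefix sums locate the reserved layers. By Lemma 6, each packet learns its rank within its type and block, together with the capacity and first layer of its type. Route inside each block to put the retained packets in their layers. Each layer now contains a single type, so Lemma 1 applies to all layers at once. ∎

### 3.2 Spraying Along a Fixed List of Shifts

A hop leaks few packets if every type is nearly uniform over the blocks. We arrange this using the shifts of [AGHP92]. Put $m=d-k$ and $\Lambda=2^{6\kappa}$. For each pair $\xi,\zeta\in\mathbb F_{2^{3\kappa}}$, form the vector
$$\big(\langle\xi^0,\zeta\rangle,\dots,\langle\xi^{m-1},\zeta\rangle\big)\in\mathbb F_2^m,$$
using the inner product of bit representations. List these vectors as $s_1,\dots,s_\Lambda$, and define
$$(Pf)(u)=\frac1\Lambda\sum_{i=1}^{\Lambda}f(u+s_i).$$

**Lemma 3.** *If $f:\mathbb F_2^m\to[0,2^k]$ has mean $\bar f$, then $\sum_u|Pf(u)-\bar f|\le2^{d-2\kappa}$.*

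*Proof.* The operator $P$ multiplies the Fourier coefficient at $\chi$ by $\mathbb E_i(-1)^{\chi\cdot s_i}$. Averaging over $\zeta$ shows that this equals the probability that $\sum_t\chi_t\xi^t=0$. For $\chi\ne0$, that probability is at most $m2^{-3\kappa}\le2^{-2\kappa}$, since $k$ is large. By Cauchy–Schwarz and Parseval's identity,
$$\mathbb E_u|Pf(u)-\bar f|\le2^{-2\kappa}\big(\mathbb E_uf(u)^2\big)^{1/2}\le2^{k-2\kappa}.$$
Multiply by $2^m$. ∎

*Proof of Theorem 2.* Rank the packets of each label in each block. Set aside fewer than $\Lambda^2$ from each such class, so that the remaining number $f_\sigma(u)$ is divisible by $\Lambda^2$. This leaks at most $2^{d-k}2^\kappa\Lambda^2=2^{d-7\kappa}$ packets. Within each class, assign the pairs $(i,j)\in[\Lambda]^2$ equally often. A packet with pair $(i,j)$ has forward shift $s_i$ and backward shift $s_j$. Compute the means $\bar f_\sigma$ by summing over blocks, and note that $\sum_\sigma\bar f_\sigma\le2^k$.

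For part 2, let $A_\sigma$ be the linear part of $F_\sigma$. A packet that starts in block $u$, with target $v=F_\sigma(u)$, takes four hops.

| Hop | Type | Capacity | Map | Block after the hop |
|---|---|---|---|---|
| 1 | $i$ | $2^k/\Lambda$ | $x\mapsto x+s_i$ | $u+s_i$ |
| 2 | $(\sigma,j)$ | $\lfloor\bar f_\sigma/\Lambda\rfloor$ | $x\mapsto F_\sigma(x)+s_j$ | $v+A_\sigma s_i+s_j$ |
| 3 | $(\sigma,i)$ | $\lfloor\bar f_\sigma/\Lambda\rfloor$ | $x\mapsto x+A_\sigma s_i$ | $v+s_j$ |
| 4 | $j$ | $2^k/\Lambda$ | $x\mapsto x+s_j$ | $v$ |

Types have at most $7\kappa\le k/2$ bits, and in each hop the capacities sum to at most $2^k$. Leaking only decreases later loads, so we may compute the loads as if no earlier hop leaked.

Hop 1 leaks nothing, since the packets in a block are split equally among the values of $i$. Hop 4 leaks nothing, since the at most $2^k$ packets with a given target are split equally among the values of $j$.

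Before hop 2, the number of packets of type $(\sigma,j)$ in block $x$ is $(Pf_\sigma)(x)/\Lambda$. Before hop 3, the number of type $(\sigma,i)$ in block $x$ is
$$\frac1\Lambda\,P(f_\sigma\circ F_\sigma^{-1})(x+A_\sigma s_i).$$
Both $f_\sigma$ and $f_\sigma\circ F_\sigma^{-1}$ have mean $\bar f_\sigma$. Rounding a capacity down loses at most one packet per type and block. By Lemma 3, each of these two hops leaks at most
$$2^\kappa\cdot2^{d-2\kappa}+2^{7\kappa}\cdot2^{d-k}=O(2^{d-\kappa})$$
packets.

For part 1, take hop 1. Follow it by a hop with type $\sigma$, capacity $2^{k-\kappa}$ and the identity map. The loads are $Pf_\sigma$, and $\bar f_\sigma\le2^{k-\kappa}$ by hypothesis. Lemma 3 bounds the leakage by $2^{d-\kappa}$. ∎

## 4 The Hashing Pass

We now show how to produce affine labels.

**Theorem 3.** *For every $\varepsilon>0$ there is a $c>0$ such that the following holds for large $d$. Suppose each node of a $d$-subcube holds at most one item, and the items have distinct keys. In $O(d)$ steps they can be rearranged, at most one per node, so that all but $2^{(1-c)d}$ of them carry a label $\sigma$ of $\lfloor\varepsilon d\rfloor$ bits with*
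$$\text{address}=H_\sigma(\text{key}).$$
*Here $H_\sigma$ is an affine map computable from $\sigma$ alone.*

### 4.1 Sorting in Small Subcubes

**Lemma 4.** *For every constant $C$ and every $d\le C\log n$, words can be sorted in a $d$-subcube in $O(d)$ steps. The same bound holds for routing a partial permutation.*

*Proof.* First let $d\le\frac13\log n$. Cut each key into $2^d$ consecutive slices and transpose, so that node $t$ holds slice $t$ of every key. Each node compares all pairs of its slices. The resulting table has $4^d\le n^{2/3}$ entries, so it fits in a word. Combine the tables in slice order, keeping the first strict comparison for each pair. Every node now knows the sorting permutation. All nodes compute the same off-line routing for it [Ben65], which takes two sweeps.

Fact 3 and Lemma 1 extend sorting from dimension $\ell$ to any dimension up to $\ell+\lfloor(\ell-1)/2\rfloor$, at a constant-factor cost. A constant number of extensions reaches $C\log n$. To route, sort by destination and then apply Fact 1. ∎

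### 4.2 One Stage

Let $r$ be a constant, to be chosen later, and put
$$g=\Big\lfloor\frac{\log n}{100}\Big\rfloor,\qquad \tau=(r+4)g,\qquad L=r\tau.$$
Since $L=O(\log n)$, Lemma 4 lets us sort in an $L$-subcube a constant number of times in $O(L)$ steps.

**Lemma 5.** *Suppose each node of an $L$-subcube holds at most one item. The items have distinct keys and integer weights in $[0,2^L]$, with total weight $W$. In $O(L)$ steps they can be rearranged, at most one per node, so that each item either fails or receives a record of $O(r\log n)$ bits. The record specifies an affine map taking the item's key to its address in the subcube. The failed items have total weight at most $3r^22^{-g}W$. The constant in $O(r\log n)$ is absolute.*

*Proof.* Fill empty nodes with dummy items of weight zero, using a flag bit and the node address to keep all keys distinct. Sort the items by key.

**The tree of intervals.** Write an address as $(p_1,\dots,p_r)$, in fields of $\tau$ bits with $p_1$ most significant. A *level-$i$ interval* is the set of items with given $p_1,\dots,p_i$. Its weight is the total weight of its items. The $2^\tau$ level-$i$ intervals with given $p_1,\dots,p_{i-1}$ are *siblings*.

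The *name* of an interval is the longest common prefix of its keys, padded to a fixed length by a one followed by zeros. Given the length of that prefix, the name is an affine function of any key in the interval.

Siblings have distinct names. At level $r$ this holds because the keys are distinct. At any other level, two disjoint intervals with the same longest common prefix $z$ would each contain a key extending $z0$ and a key extending $z1$. That contradicts the sorted order.

Every node learns the names and weights of its $r$ intervals. Thus each subcube along field $i$ holds a family of level-$i$ siblings, one per node. Changing $p_{i+1},\dots,p_r$ gives identical copies of this family. All copies perform the same computation, and only one copy is counted in sums of weights.

**Codes.** We give the siblings in each family distinct $\tau$-bit *codes*. This takes $r$ rounds, run for all families at all levels together. Each round gives every interval a *digit* of $g$ bits.

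At the start of a round, each family is sorted by the digits assigned so far, and all digit sequences occur equally often in it. Cut it into *clusters* of $G=2^{4g}$ consecutive intervals. The members of a cluster agree on all previous digits. We will assign each new digit to exactly $2^{3g}$ members of every cluster and sort again, which preserves the invariant. After $r$ rounds, the code of an interval is its position in its family. It consists of its $r$ digits followed by a *tail* of $4g$ bits.

**One round.** Regard the bits of a name $x$ as the coefficients of a polynomial $Q_x(X,Y)$ over $\mathbb F_2$, of degree less than $D=O(\sqrt n)$ in each variable. Let $q$ be a power of two with $n^{0.7}\le q<2n^{0.7}$. For $\alpha,\alpha',\beta\in\mathbb F_q$, define the $\mathbb F_2$-linear map
$$h(x)=\text{the first }g\text{ bits of }\beta\,Q_x(\alpha,\alpha').$$
One triple is chosen for the whole $L$-subcube, in three votes. In a vote, each cluster computes the weight that would fail under each of the $q$ options. These vectors have $O(q\log n)=O(n)$ bits. We sum them over all clusters at all levels and choose the best option. The intervals have total weight $rW$.

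*Vote 1 chooses $\alpha$.* A whole cluster fails if two of its polynomials $Q_x(\alpha,Y)$ coincide. For random $\alpha$, this has probability at most $G^2D/q=O(n^{-0.12})\le2^{-g}$.

To evaluate the options, divide the powers of $Y$ among the $G$ nodes of the cluster. Transpose, so that each node receives the coefficients of its powers from all $G$ names, which is $O(n)$ bits. For each $\alpha$ and each pair of names, the node records whether those coefficients agree at $X=\alpha$. Take the conjunction of these tables over the cluster. Each table has $qG^2=O(n^{0.78})$ bits.

Once $\alpha$ is fixed, the polynomials $Q_x(\alpha,Y)$ and weights of a whole cluster fit in $O(GD\log n)=O(n)$ bits. Give them to all its nodes. The options in the other two votes can then be evaluated locally.

*Vote 2 chooses $\alpha'$.* A surviving cluster fails if two of its values $Q_x(\alpha,\alpha')$ coincide. Again the probability is at most $G^2D/q\le2^{-g}$.

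*Vote 3 chooses $\beta$.* In a surviving cluster, let $n_b$ be the number of names with $h(x)=b$. For each $b$ with $n_b>2^{3g}$, the lightest $n_b-2^{3g}$ of these intervals fail. For random $\beta$, two distinct values collide with probability exactly $2^{-g}$, so
$$\mathbb E\sum_b(n_b-2^{3g})^2=G+G(G-1)2^{-g}-G^22^{-g}\le G.$$
The fraction of the cluster's weight that fails is at most $\max_b(n_b-2^{3g})/2^{3g}$. Its expectation is therefore at most $\sqrt G/2^{3g}=2^{-g}$.

An interval that has not failed in this round receives the digit $h(x)$. The others fill the vacant digits of their clusters in a fixed order. The best option in each vote is no worse than the average, so intervals of total weight at most $3\cdot2^{-g}rW$ fail in the round.

**Moving the items.** Return the codes to their intervals. Send each item to the concatenation of the codes of its $r$ intervals. This is a permutation of the subcube, since siblings have distinct codes.

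An item fails if one of its intervals failed in some round. The failed items have weight at most $3r^22^{-g}W$. Any other item records its $r$ prefix lengths, its $r$ tails and the $r$ triples $(\alpha,\alpha',\beta)$. These $O(r\log n)$ bits express all $r^2$ digits of its address as affine functions of its key, and give the remaining bits explicitly. ∎

### 4.3 Combining the Stages

*Proof of Theorem 3.* Since $L=\Theta(r^2\log n)$, we can choose $r$ so that a record and a failure flag occupy at most $\varepsilon L/4$ bits. Cut the address into $\lfloor d/L\rfloor$ fields of $L$ bits and a remainder. In stage $t$, apply Lemma 5 in all subcubes along field $t$. Later stages do not alter this field, and the total time is $O(d)$.

The weights prevent many items from failing often. An item that has failed $f$ times has *potential* $2^{gf}$. In each subcube, scale the potentials so that the largest is $2^L$, and round up to obtain the weights. Rounding at most doubles the total. The items failing in a stage therefore hold at most a $6r^22^{-g}$ fraction of the potential, and the total potential grows by a factor of at most $1+6r^2$.

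It follows that the number of items with at least $\varepsilon d/(4L)$ failures is at most
$$2^d(1+6r^2)^{d/L}\,2^{-g\varepsilon d/(4L)}\le2^{(1-c)d},\qquad c=\frac{\varepsilon}{8r(r+4)},$$
because $\log(1+6r^2)\le g\varepsilon/8$ for large $n$. These items receive no label.

The label of any other item lists, stage by stage, the flag followed by either its record or, if it failed, the $L$ address bits themselves. It ends with the remainder of the address. Its length is at most $\varepsilon d/4+\varepsilon d/4+L\le\lfloor\varepsilon d\rfloor$, and we pad it to that length. ∎

### 4.4 Counting Repeated Keys

A labeled key can be at only $2^{\varepsilon d}$ addresses, all computable from the key. This turns the hashing pass into a dictionary.

**Lemma 6.** *Fix $\gamma>0$ and let $d$ be large. Suppose each node of a $d$-subcube holds at most one key, with repetitions allowed. Each of the following takes $O(d)$ steps.*

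1. *Given a list $X$ of at most $2^{(1-\gamma)d}$ values, stored one per node, compute the multiplicity of each. Every node learns whether its key is in $X$. If so, it also learns its rank among the equal keys, in some order, and any word attached to that entry of $X$.*
2. *List the values with multiplicity at least $2^{\gamma d}$.*

*Proof.* Run the hashing pass on copies of the keys, with $\varepsilon=\gamma/4$ and the following change. Each item has a *size* $2^j$, initially one. At the start of a stage, sort each $L$-subcube by value and size. Cut each run of identical items into pieces whose lengths are distinct powers of two. Merge a piece of length $2^i$ into its first item, which now has size $2^{j+i}$ and keeps its own label and potential.

The triples $(\text{value},j,i)$ in the subcube are now distinct. Use them as the keys in Lemma 5, and add $(j,i)$ to the record, which still has $O(r\log n)$ bits. Merging only decreases the total potential, so the proof of Theorem 3 applies. At the end, the unlabeled survivors are sparse. The address of a labeled survivor is determined by its value and label, so each value has at most $2^{\varepsilon d}$ labeled survivors.

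We can also send information from survivors back to the original nodes. For the item it held at the start of a stage, each node remembers the exponent $j$, the item's index $a\ge0$ within its piece, and the address in the $L$-subcube at which the merged item ended the stage. This is $O(L)$ bits per stage and $O(d)$ bits in all. To reverse a stage, nodes read from the remembered addresses, using Lemma 4 and a segmented broadcast. If the merged item owns the ranks starting at $\rho$, the constituent receives those starting at $\rho+a2^j$.

For part 1, generate all pairs consisting of a value in $X$ and a label. They form a sparse set, so by Fact 2 we can mark the survivors at the corresponding addresses. Mark all unlabeled survivors too. The marked survivors are sparse and include every survivor whose value is in $X$. Sort them together with $X$, and take segmented prefix sums of their sizes. Return the answers to the survivors and reverse the pass.

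For part 2, mark the unlabeled survivors and those of size at least $2^{\gamma d/2}$. This is again a sparse set. The unmarked survivors of any value have total size at most $2^{3\gamma d/4}$. Hence a value of multiplicity at least $2^{\gamma d}$ has marked size at least $2^{\gamma d/2}$. At most $2^{(1-\gamma/2)d}$ values have that much marked size. List them by Fact 2, and compute their exact multiplicities by part 1. ∎

## 5 Permutation Routing

**Theorem 4 (Theorem 1.1).** *For all $d\le n$, we have $R(d)=O(d)$.*

*Proof.* If $d$ is not large, use Lemma 4. Otherwise put $\kappa=\lfloor d/1000\rfloor$ and $k=20\kappa$. Write each destination as $(v,\ell)$, where $\ell$ consists of the low $k$ bits.

**Step 1: move packets to their destination layers.** Apply Theorem 2.1 with the $k$-bit labels $\ell$ and blocks of dimension $20k$. Each label occurs at most $2^{d-k}$ times, because destinations are distinct. Then permute the address bits, by Lemma 1, so that the field containing $\ell$ becomes the low $k$ bits. From now on, blocks have dimension $k$. Within any layer, the packets have distinct values of $v$.

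**Step 2: hash.** Apply Theorem 3 in every layer, with keys $v$, dimension $m=d-k$ and $\varepsilon=1/4000$. Unlabeled packets leak. Every other packet is in a block $u=Av+b$, where $A$ and $b$ are determined by its label.

**Step 3: make the maps invertible.** A label whose matrix has rank less than $(1-2\varepsilon)m$ is carried by at most $2^{(1-2\varepsilon)m}$ packets per layer. Let all such packets leak. There are at most $2^{(1-\varepsilon)m}$ per layer.

Any other matrix $A$ has corank $\rho\le2\varepsilon m$. By a fixed rule, choose a matrix $E$ of rank $\rho$ that maps $\ker A$ onto a complement of the image of $A$. Then $A+E$ is invertible. Append to the label the $\rho$ coordinates of $Ev$ in the image of $E$. The new label $\sigma$ has at most $3\varepsilon m\le\kappa$ bits, and it determines the invertible affine map
$$F_\sigma(u)=(A+E)^{-1}(u+b+Ev),$$
in which $Ev$ is a constant read from $\sigma$. This map takes the packet's current block to $v$.

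**Step 4: spray and deliver.** Apply Theorem 2.2 to bring the packets to their destination blocks. Then route inside each block.

**Step 5: deliver the leakage.** Packets leak on a constant number of occasions, and each time they form a sparse set. Deliver them by Fact 2.

**Time.** The steps give
$$R(d)\le C_1d+2R(400\kappa)+5R(20\kappa)$$
for an absolute constant $C_1$, which we take large enough to cover the base case. The recursive dimensions sum to $900\kappa\le0.9d$. By induction, $R(d)\le10C_1d$.

**Space.** While deeper calls run, a call of dimension $d$ keeps $O(d)$ bits per node and per packet. Nested dimensions decrease geometrically, so this totals $O(n)$ bits.

The call must also store its leaked packets. For a small absolute constant $c'$, there are at most $2^{d-\lfloor c'd\rfloor-1}$ of them. As they leak, use Fact 1 to park them at distinct nodes whose addresses have exactly $\lfloor c'd\rfloor$ trailing zeros. All recursive calls act on the lowest dimensions, and nested calls have different values of $\lfloor c'd\rfloor$. So each node holds at most one parked packet. ∎

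## 6 Sorting

**Theorem 5 (Theorem 1.2).** *Any $N$ one-word keys can be sorted in $O(n)$ steps.*

*Proof.* Append the initial addresses to make the keys distinct. Let $S(d)$ be the time to sort in a $d$-subcube. If $d$ is not large, then $S(d)=O(d)$ by Lemma 4.

Otherwise, cut the keys into $B=O(n/d)$ characters of $\lfloor d/20\rfloor$ bits, the last possibly shorter. In this proof, prefixes consist of whole characters. A prefix is *heavy* if at least $2^{d/10}$ keys extend it, and *light* otherwise. The empty prefix is heavy, a whole key is light, and there are at most $B2^{0.9d}$ heavy prefixes.

**Finding the shortest light prefix.** Every key runs a binary search on prefix length, for $\lceil\log B\rceil$ rounds. We maintain a list $X$ of heavy prefixes that is closed under taking prefixes. In a round, each unfinished key submits the prefix it is testing. By Lemma 6.2, find the strings submitted at least $2^{d/10}$ times, and add them and their prefixes to $X$. All these lists are sparse. By Lemma 6.1, answer "heavy" exactly when the submitted string is in $X$.

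We claim that all answers are correct. An answer of "heavy" clearly is. Suppose inductively that earlier answers were correct, and that a key $y$ now submits a heavy prefix $p$. If every key extending $p$ has received the same answers as $y$, then all of them submit $p$, and it enters $X$.

Otherwise, some key $y'$ extending $p$ has received a different answer. On the first such occasion, $y$ and $y'$ tested the same length. That length exceeds the length of $p$, since correct answers on equal strings agree. As $y$ is now testing a shorter prefix, $y$ was told "light" and $y'$ was told "heavy". So an extension of $p$ is already in $X$, and therefore so is $p$. This proves the claim.

**Sorting the buckets.** Keys with the same shortest light prefix form a *bucket*. A bucket consists of all keys extending that prefix. It is therefore an interval in the sorted order, with fewer than $2^{d/10}$ keys.

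Each bucket's prefix is a one-character extension of the empty string or of a member of $X$. There are at most $B2^{0.95d}\le2^{0.96d}$ such extensions. List them lexicographically, and apply Lemma 6.1 with every key submitting its bucket's prefix. Prefix sums of the multiplicities give each bucket its final interval of nodes. The ranks give its keys distinct nodes in that interval. Move the keys there by Theorem 4.

Put $d'=\lceil d/10\rceil+1\le d/8$. Sort each aligned interval of $2^{d'}$ nodes recursively. Then do the same for the intervals offset by $2^{d'-1}$, using cyclic shifts and leaving the interval that wraps around untouched. Sorting an interval keeps every bucket in place and keeps sorted buckets sorted. Each bucket lies within an interval of one of the two families, so the array is now sorted.

The two recursive calls need no additional stored data. Since $\log B=O(\sqrt{n/d})$,
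$$S(d)\le O(d\log B)+R(d)+2S(d')\le O(\sqrt{nd})+2S(d').$$
As $2\sqrt{d'}\le\sqrt{d/2}$, induction gives $S(d)=O(\sqrt{nd})$. In particular, $S(n)=O(n)$. ∎

**Corollary 1 (Theorem 1.3).** *Routing and sorting take $O(\log N)$ steps on the shuffle-exchange and de Bruijn networks.*

*Proof.* Our algorithms are normal and keep $O(1)$ words per node, so the standard simulation applies [Lei92]. Store the state of hypercube node $x$ at the rotation of $x$ that puts the current dimension last. Communication then uses an exchange edge, and changing the dimension by one uses a shuffle edge. The de Bruijn network simulates each of these steps in constant time. ∎

## 7 Conclusion

Randomness is not needed to route permutations, or to sort one-word keys, in logarithmic time on the hypercube. We end with one extension and two remaining questions.

### 7.1 Many Requests to One Node

Sorting also handles traffic that is not a permutation, by the reduction of [NS81].

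**Proposition 1.** *Suppose every node stores a word and requests the word of an arbitrary node. All requests can be answered deterministically in $O(\log N)$ steps.*

*Proof.* Sort the requests by target. The first request in each run fetches its word by order-preserving routing and broadcasts it to the run. Route the answers back by Theorem 1.1. ∎

Concurrent writes are treated in the same way. Thus one step of an $N$-processor CRCW PRAM with $O(N)$ words of memory can be simulated deterministically in $O(\log N)$ steps on any of these networks.

### 7.2 More Restrictive Models

Lemma 4 and the votes in Lemma 5 pack tables of size $n^{\Omega(1)}$ into single words, and then perform many bit operations on them. Can the $O(\log N)$ bound be achieved with only a constant number of standard word instructions per step?

The hashing pass also depends on keys being bit strings. Theorem 1.1 shows that moving keys to their places takes $O(\log N)$ steps once their ranks are known. Whether comparisons alone can find those ranks deterministically in $O(\log N)$ steps remains open.
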